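\documentclass{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\hypersetup{hidelinks}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newcommand{\Sone}{\mathbb S^1}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\ba}{\mathbf a}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\DimH}{\dim_{\mathrm H}}
\newcommand{\DimB}{\dim_{\mathrm B}}

\title{The Dimension of Every Solenoidal Attractor\\ with Linear Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

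\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the skew products
\[
T(x,y)=(\ell x,Ay+\phi(x))
\]
of $\Sone\times\R^d$, where $A$ is any invertible linear contraction and $\phi$ is any Lipschitz function. We compute the dimension of the attractor with no genericity, transversality or analyticity assumption. Its Hausdorff dimension, its box dimension and the dimension of its SRB measure all equal one plus the affinity dimension of $A|_{V_\phi}$, where the subspace $V_\phi$ is read off from the Fourier coefficients of $\phi$. When $\ell|\det A|>1$, the SRB measure is absolutely continuous if and only if $V_\phi=\R^d$. We also obtain an explicit dimension formula over every expanding toral endomorphism.
\end{abstract}

\section{Introduction}

The SRB measure of a hyperbolic attractor describes the statistics of almost every orbit in its basin. It is smooth along unstable manifolds and usually fractal across them. Kaplan and Yorke \cite{KY} predicted that, for typical systems, its dimension is determined by the Lyapunov exponents. The prediction has exceptions, and a theorem about typical systems does not say whether a given system is one of them.

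In this paper we determine all the exceptions, together with their dimension, for the maps
\[
T:\Sone\times\R^d\to\Sone\times\R^d,\qquad T(x,y)=(\ell x,Ay+\phi(x)).
\]
Here $\ell\ge2$ is an integer, $A\in GL_d(\R)$ has spectral radius $\rho(A)<1$, and $\phi:\Sone\to\R^d$ is Lipschitz. We write $\Lambda^\phi$ for the attractor and $\mu_\phi$ for the SRB measure. Their slice and conditional measure over $x$ are $\Lambda^\phi_x$ and $\mu_{\phi,x}$. Both are defined for every $x$, see section \ref{sec:setting}.

Let $\rho_1\ge\dots\ge\rho_d$ be the moduli of the eigenvalues of $A$. Falconer's affinity dimension \cite{Fa}, denoted by $\dim_L(A,\ell)$, is the largest $s\in[0,d]$ such that
\[
\ell\,\rho_1\cdots\rho_k\,\rho_{k+1}^{s-k}\ge1,\qquad k=\lfloor s\rfloor,
\]
the last factor being omitted when $s=d$. The Kaplan--Yorke value for $T$ is $1+\dim_L(A,\ell)$, and it is always an upper bound. The system is \emph{thin} if $\ell|\det A|<1$ and \emph{fat} if $\ell|\det A|>1$.

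Two methods have been used to reach this bound. The first assumes that the unstable leaves cross transversally. It was developed in the thin regime by Bothe \cite{Bo}, Simon \cite{Si} and Bortolotti and da Silva \cite{BS}. In the fat regime it gives absolute continuity, as shown by Tsujii \cite{Ts}, see also \cite{AGT,BB}. Galli, Passaglia and Ulliana \cite{GPU} recently replaced transversality by a derivative dispersion condition. For arbitrary $d$ and $A$, they obtained the expected dimension in the thin regime and absolute continuity in the fat one, for almost every $\phi$ of class $C^r$ with $r>(d+3)/2$.

The second method rests on Hochman's inverse theorem for entropy \cite{Ho}, and it applies to individual analytic functions. With it Ren proved that $\Lambda^\phi$ is either a graph or has the expected dimension, when $d=1$ \cite{Ren1} and when $A$ is a planar similarity with irrational angle \cite{Ren2}. For the parallel problems on Weierstrass-type graphs and surface repellers we refer to \cite{RS,W,LPTX}. Leclerc and Ren \cite{LR} ask whether an area expanding analytic skew product, whose attractor is not a graph, must have an absolutely continuous SRB measure.

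There is one evident way to lose dimension: a change of coordinates $(x,y)\mapsto(x,y-g(x))$ may send the attractor into $\Sone\times V$, for a proper $A$-invariant subspace $V$. The smallest such subspace can be computed. For $k\in\Z$ not divisible by $\ell$, set
\[
c_k=\sum_{j\ge0}A^j\,\widehat\phi(\ell^jk)\in\mathbb C^d,
\]
and let $V_\phi\subset\R^d$ be the smallest $A$-invariant subspace containing the real and imaginary parts of all the $c_k$. Our main result says that there is no other way to lose dimension.

\begin{letterthm}\label{thm:A}
Let $\ell\ge2$, let $A\in GL_d(\R)$ with $\rho(A)<1$, and let $\phi:\Sone\to\R^d$ be Lipschitz. Put $s=\dim_L(A|_{V_\phi},\ell)$. Then $\mu_\phi$ is exact dimensional and
\[
\dim\mu_\phi=\DimH\Lambda^\phi=\DimB\Lambda^\phi=1+s .
\]
For every $x\in\Sone$, the measure $\mu_{\phi,x}$ is exact dimensional and $\dim\mu_{\phi,x}=\DimH\Lambda^\phi_x=\DimB\Lambda^\phi_x=s$.
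\end{letterthm}

\begin{letterthm}\label{thm:B}
In the same setting, assume that $\ell|\det A|>1$. Then $\mu_\phi$ is absolutely continuous if and only if $V_\phi=\R^d$.
\end{letterthm}

Finitely many of the vectors $c_k$, $k>0$, can be prescribed freely by adding a trigonometric polynomial to $\phi$. Hence the functions with $V_\phi\ne\R^d$ form a closed set of infinite codimension. If $A$ has no invariant subspace other than $0$ and $\R^d$, then $V_\phi=\R^d$ as soon as $\Lambda^\phi$ is not a graph. Thus Ren's dichotomy for the dimension holds for Lipschitz functions. In particular, for such $A$, Ren's condition $(\mathbf H)$ suffices without analyticity, contrary to the expectation stated in \cite{GPU}. Theorem \ref{thm:B} answers the question of \cite{LR} for the present family.

The method also works over a torus. There a second obstruction appears, of the kind observed by Gr\"oger and Hunt \cite{GH}: some fiber coordinates may be driven by a proper factor of the base.

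\begin{letterthm}\label{thm:C}
Let $T(x,y)=(Ex,Ay+\phi(x))$, where $E$ is an expanding linear endomorphism of $\T^u$, $A$ is as above and $\phi:\T^u\to\R^d$ is Lipschitz. Then the conclusions of Theorem \ref{thm:A} hold with $s$ replaced by the number $s_\phi$ of formula \eqref{eq:formula}, and $1+s$ by $u+s_\phi$. If the characteristic polynomial of $E$ is irreducible over $\mathbb Q$, then $s_\phi=\dim_L(A|_{V_\phi},\ell)$ with $\ell=|\det E|$, and Theorem \ref{thm:B} holds too.
\end{letterthm}

So the dimension of each of these attractors is the sum of the dimensions of its stable and unstable slices, as Hasselblatt and Schmeling \cite{HS} conjectured for typical hyperbolic sets.

\begin{example}\label{ex:SW}
Let $d=2$ and $\phi(x)=(\cos2\pi x,\sin2\pi x)$. For all $\ell$ and $A$, the attractor has dimension $1+\dim_L(A,\ell)$, and $\mu_\phi$ is absolutely continuous if $\ell|\det A|>1$.
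\end{example}

For $\ell=3$ and $A=\lambda\,\mathrm{Id}$ this gives the optimal threshold $\lambda>1/\sqrt3$, where \cite{GPU} requires $\lambda>\sqrt{2/3}$. The next example shows that the formula for the fibers does not extend to H\"older functions.

\begin{example}\label{ex:holder}
Let $d=1$, $A=\lambda\in(0,1/\ell]$ and $0<\alpha<1$. There is an $\alpha$-H\"older function $\phi$ with $V_\phi=\R$ such that, for a set of $x$ of positive measure, $\mu_{\phi,x}$ does not have dimension $\dim_L(\lambda,\ell)$.
\end{example}

We do not decide absolute continuity when $\ell|\det A|=1$. Unlike \cite{AGT,GPU}, we obtain no Sobolev bound on the density.

\paragraph{Method} As in Hochman's work, we compare the entropy of the fiber measures at their natural scale with an entropy at an exponentially finer scale. We use partitions adapted to $A$, as do Feng and Hu \cite{FH} and Rapaport \cite{Ra}. The inverse theorem is replaced by a study of the tail $\sigma$-algebra of $T$ for the infinite Lebesgue measure. The vertical translations acting trivially on this $\sigma$-algebra form a closed group, which is Schmidt's group of essential values \cite{Sc}. Since $A$ contracts, this group is a linear subspace. The entropy is maximal along it, and if it is trivial then nothing is gained at the finer scale. This part only needs $\phi$ to be measurable.

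The Lipschitz hypothesis is used to show that the returns of a typical unstable leaf to a fiber are exponentially separated. For absolute continuity we apply the measurable result to the system that also records the slope of the leaf, and conclude with a theorem of De Philippis and Rindler \cite{DR}.

\paragraph{Structure of the Paper} Section \ref{sec:setting} fixes the notation and states the general results, from which section \ref{sec:intro} deduces those above. Section \ref{sec:entropy} contains preliminaries on entropy. Section \ref{sec:tail} studies tail functions and proves Theorem \ref{thm:1}. Section \ref{sec:separation} proves the separation estimate. The dimension is computed in section \ref{sec:dimension}, and absolute continuity is proved in section \ref{sec:ac}.

\section{Setting and Results}\label{sec:setting}

From now on $E$ is a $u\times u$ integer matrix whose eigenvalues have modulus greater than one, $\ell=|\det E|$, and
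\[
T(x,y)=(Ex,Ay+\phi(x)),\qquad(x,y)\in\T^u\times\R^d .
\]
After a linear change of the variable $y$ we have $\|A\|<1$. The function $\phi$ is bounded and Borel, and we say so when it is Lipschitz. Constants $C,c>0$ depend only on the system and may change from line to line.

\subsection{Symbolic Setting}

Let $\A\subset\Z^u$ be a set of representatives of $\Z^u/E\Z^u$. Let $\nu$ be the uniform Bernoulli measure on $\A^\infty$, let $\sigma$ be the shift, and write $[\ba]_n=(a_1,\dots,a_n)$. For $x\in\R^u$ and $\ba\in\A^\infty$ put $x_0=x$ and $x_j=E^{-1}(x_{j-1}+a_j)$. Modulo $\Z^u$, the point $x_n$ runs once through the preimages of $x$ under $E^n$ as $[\ba]_n$ runs through $\A^n$. We define
\[
S_n(x,\ba)=\sum_{j=1}^nA^{j-1}\phi(x_j),\qquad S(x,\ba)=\sum_{j\ge1}A^{j-1}\phi(x_j),
\]
so that
\begin{equation}\label{eq:rec}
S(x,\ba)=S_n(x,\ba)+A^nS(x_n,\sigma^n\ba),\qquad T^n(x_n,y)=(x,S_n(x,\ba)+A^ny).
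\end{equation}
If $\sigma^n\ba'=\sigma^n\ba$, and $x_j'$ are the points attached to $(x,\ba')$, then for some $k\in\Z^u$
\begin{equation}\label{eq:close}
x_j'-x_j=E^{-j}k\quad\text{and}\quad|x_j'-x_j|\le C\|E^{n-j}\|\qquad\text{for all }j\ge n.
\end{equation}

The set $\Lambda^\phi_x$ is the range of $S(x,\cdot)$, and $\mu_{\phi,x}$ is the law of $S(x,\cdot)$ under $\nu$. Let $\PP$ be the product of Lebesgue measure on $[0,1)^u$ with $\nu$. Then $\mu_\phi$ is the law of $(x,S)$. The sequence $(x_j\bmod\Z^u)_{j\ge0}$ determines $(x,\ba)$, and it is distributed according to Haar measure on the compact group $\Sigma$ of backward orbits of $E$. In particular it is stationary and mixing, so $(T,\mu_\phi)$ is mixing.

If $\phi$ is Lipschitz, the functions $S(\cdot,\ba)$ are uniformly Lipschitz. For almost every $x$, the function $\phi$ is differentiable at all the preimages of $x$. At such $x$ the functions $S(\cdot,\ba)$ are differentiable, uniformly in $\ba$, and
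\begin{equation}\label{eq:der}
DS(x,\ba)=\big(D\phi(x_1)+A\,DS(x_1,\sigma\ba)\big)E^{-1}.
\end{equation}

\subsection{Normal Form and Quotients}

Let $\phi$ be Lipschitz, let $\cK=\Z^u\setminus E^T\Z^u$, and put $c_k=\sum_{j\ge0}A^j\widehat\phi((E^T)^jk)$ for $k\in\cK$. These vectors define $V_\phi$ as in the introduction. The following reduction is standard, see \cite{BKRU} for $u=d=1$.

Let $\cL\psi(x)=\ell^{-1}\sum_{Ex'=x}\psi(x')$, so that $\widehat{\cL\psi}(k)=\widehat\psi(E^Tk)$. The functions $\psi=\sum_{j\ge0}A^j\cL^j\phi$ and $g=\cL\psi$ are Lipschitz. The map $(x,y)\mapsto(x,y-g(x))$ conjugates $T$ to the system defined by
\[
\phi+Ag-g\circ E=\psi-(\cL\psi)\circ E=\sum_{k\in\cK}c_ke^{2\pi ik\cdot x},
\]
where the series converges in $L^2$. This conjugacy is bi-Lipschitz and translates the fibers, so it affects none of our statements. \emph{In sections \ref{sec:separation}--\ref{sec:ac}, a Lipschitz $\phi$ is assumed to be in this normal form.} In particular $\cL\phi=0$, and $S(x,\cdot)$ has mean zero.

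For an $A$-invariant subspace $W$ we put $\chi(W)=-\log|\det A|_W|$, and we abbreviate $\chi=\chi(\R^d)$. Let $\pi_W:\R^d\to\R^d/W$ be the projection. It maps $T$ to a system of the same kind, whose series is $\pi_WS$.

Let $\Gamma_W\subset\R^u$ be the smallest $E^T$-invariant subspace containing all $k\in\cK$ with $\pi_Wc_k\ne0$, and put
\[
\ell_W=\big|\det E^T|_{\Gamma_W}\big|,
\]
with $\ell_W=1$ if $\Gamma_W=0$. The subspace $\Gamma_W^\perp$ is rational and $E$-invariant. In normal form, $\pi_W\phi$ is a function on the torus $\T_W=\R^u/(\Gamma_W^\perp+\Z^u)$, on which $E$ acts with degree $\ell_W$. Given $x$, the image of $x_n$ in $\T_W$ is uniformly distributed on $\ell_W^n$ points.

\subsection{Two Entropy Rates}

For $L\in GL_d(\R)$ let $\cD_L$ be the partition of $\R^d$ into the cells $L(k+[0,1)^d)$, $k\in\Z^d$. We write $\cD_n=\cD_{A^n}$, and $\cD_n(y)$ for the cell containing $y$. With $H$ denoting Shannon entropy, put $e_n(S)=H(\cD_n(S)\mid x)$ and
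\[
h(S)=\lim_{n\to\infty}\frac{e_n(S)}n,\qquad
h_*(S)=\sup_{K\in\N}\ \liminf_{n\to\infty}\frac1nH\big(\cD_{Kn}(S)\mid x,\sigma^n\ba\big).
\]
The limit exists by Lemma \ref{lem:super}. The second rate measures how many of the $\ell^n$ points with a given tail $\sigma^n\ba$ can be distinguished at an exponentially small scale. Both rates are independent of the linear coordinates, and neither increases when we pass to a quotient.

\subsection{Main Results}

The first result requires no regularity. For $u=d=1$ and $\phi$ constant on each interval $[k/\ell,(k+1)/\ell)$, it reduces to a case of Hochman's theorem \cite{Ho}.

\begin{theorem}\label{thm:1}
For every bounded Borel $\phi$ there is an $A$-invariant subspace $W$ such that
\[
h(S)\ge\chi(W)+h(\pi_WS)\qquad\text{and}\qquad h(\pi_WS)\ge h_*(\pi_WS).
\]
\end{theorem}

\begin{proposition}\label{prop:sep}
If $\phi$ is Lipschitz, then $h_*(\pi_WS)\ge\log\ell_W$ for every $A$-invariant subspace $W$.
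\end{proposition}

Let $e^{-\chi_1}>\dots>e^{-\chi_p}$ be the distinct moduli of the eigenvalues of $A$, and let $\R^d=Y_1\oplus\dots\oplus Y_p$ be the corresponding invariant splitting. Every invariant subspace $W$ is the sum of the spaces $W\cap Y_j$. We define
\begin{equation}\label{eq:formula}
f_i(W)=\log\ell_W+\sum_{j\le i}\chi_j\dim(W\cap Y_j),\qquad h_i=\min_Wf_i(W),\qquad s_\phi=\sum_{i=1}^p\frac{h_i-h_{i-1}}{\chi_i}.
\end{equation}
Here $W$ ranges over the $A$-invariant subspaces, and $h_0=0$. The minimum exists because $f_i$ takes finitely many values. The last expression has the shape of the Ledrappier--Young formula \cite{LY}, with explicit partial entropies.

\begin{theorem}\label{thm:2}
Let $\phi$ be Lipschitz. Then $\mu_\phi$ and all the $\mu_{\phi,x}$ are exact dimensional, and
\[
\dim\mu_\phi=\DimH\Lambda^\phi=\DimB\Lambda^\phi=u+s_\phi,\qquad
\dim\mu_{\phi,x}=\DimH\Lambda_x^\phi=\DimB\Lambda_x^\phi=s_\phi .
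\]
\end{theorem}

\begin{theorem}\label{thm:3}
Let $\phi$ be Lipschitz. If $\log\ell_W+\chi(W)>\chi$ for every $A$-invariant subspace $W\ne\R^d$, then $\mu_\phi$ is absolutely continuous. If $\log\ell_W+\chi(W)<\chi$ for some invariant $W$, then $\Leb(\Lambda^\phi)=0$.
\end{theorem}

\section{Proof of the Statements in the Introduction}\label{sec:intro}

\begin{proof}[Proof of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}]
The first part of Theorem \ref{thm:C} is Theorem \ref{thm:2}. Suppose that the characteristic polynomial of $E$ is irreducible, as it is when $u=1$. Then no proper $E^T$-invariant subspace contains a nonzero integer vector. So $\ell_W=1$ if $W\supset V_\phi$, and $\ell_W=\ell$ otherwise. This gives
\[
h_i=\min\Big\{\log\ell,\ \sum_{j\le i}\chi_j\dim(V_\phi\cap Y_j)\Big\},
\]
and therefore $s_\phi=\dim_L(A|_{V_\phi},\ell)$. If $V_\phi=\R^d$ and $\log\ell>\chi$, the first part of Theorem \ref{thm:3} applies. If $V_\phi\neq\R^d$, its second part applies with $W=V_\phi$.
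\end{proof}

\begin{proof}[Proof of Example \ref{ex:SW}]
We have $c_1=\frac12(1,-i)$, so $V_\phi=\R^2$.
\end{proof}

\begin{proof}[Proof of Example \ref{ex:holder}]
Take the distribution function of the natural measure on a self-similar Cantor set of dimension $\alpha$. Glue it to its mirror image, and rescale the variable to fit a short arc $I$ not containing $0$. This gives a nonzero $\alpha$-H\"older function $\phi\ge0$ supported in $I$. It is locally constant outside a closed set whose $\delta$-neighborhood has measure at most $C\delta^{1-\alpha}$, with $C$ independent of $I$.

The slice $\Lambda^\phi_0$ contains $0$ and a positive number, so $\Lambda^\phi$ is not a graph. The reduction to normal form is valid for continuous $\phi$, with a continuous $g$, and it shows that $V_\phi=\R$.

If $I$ is short enough, then
\[
\sum_{j\ge1}\PP\big(\phi(x_j+\ell^{-j})\ne\phi(x_j)\big)\le\sum_{j\ge1}\min\big\{2|I|,\,C\ell^{-j(1-\alpha)}\big\}<1.
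\]
The translation $(x_j)\mapsto(x_j+\ell^{-j})$ of $\Sigma$ therefore leaves $S$ unchanged with positive probability. It preserves $\PP$ and $x_0$, and it changes $x_1$. Hence $H(a_1\mid x,S)>0$, and $h(S)<\log\ell$ by Lemma \ref{lem:fold} below. If almost every $\mu_{\phi,x}$ had dimension $\log\ell/\log(1/\lambda)$, Fatou's lemma would give $h(S)\ge\log\ell$.
\end{proof}

\section{Entropy of the Fiber Measures}\label{sec:entropy}

We say that $X$ \emph{nearly determines} a discrete variable $X'$ if each value of $X$ is compatible with at most $C$ values of $X'$. In that case $H(X'\mid X)\le\log C$. Since $\|A\|<1$ and $S$ is bounded, the following hold uniformly in $n,m\ge0$.
\begin{itemize}
\item $\cD_{n+m}(y)$ nearly determines $\cD_n(y)$ and $\cD_{n+m}(\pi_Wy)$.
\item $(x,[\ba]_n)$ nearly determines $\cD_n(S)$.
\item A cell of $\cD_n$ meets at most $Ce^{m\chi}$ cells of $\cD_{n+m}$, by a comparison of volumes.
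\end{itemize}
We write $H_x$ for entropy with $x$ fixed, and $e_n(S;x)=H_x(\cD_n(S))$.

\begin{lemma}\label{lem:super}
For every invariant $W$ and all $x,n,m$,
\begin{equation}\label{eq:super}
H_x\big(\cD_{n+m}(\pi_WS)\mid\cD_n(S)\big)\ge\ell^{-n}\sum_{E^nx'=x}e_m(\pi_WS;x')-C.
\end{equation}
The limit $h(S)$ exists, and $h(S)\le\chi$. If $\phi$ is Lipschitz, then $\liminf_n\frac1n\inf_xe_n(S;x)\ge h(S)$.
\end{lemma}

\begin{proof}
Conditioning on $[\ba]_n$ in place of $\cD_n(S)$ increases the left side of \eqref{eq:super} by at most $C$. Given $[\ba]_n$, the vector $A^{-n}S$ is a translate of $S(x_n,\sigma^n\ba)$. This proves \eqref{eq:super}. For $W=0$ we obtain
\begin{equation}\label{eq:super2}
e_{n+m}(S;x)\ge e_n(S;x)+\ell^{-n}\sum_{E^nx'=x}e_m(S;x')-C .
\end{equation}
Integrating in $x$ shows that $e_n(S)-C$ is superadditive. Also $e_n(S)\le n\chi+C$.

Let $\phi$ be Lipschitz and fix $m$. If $x'$ and $x''$ are close enough, then $|A^{-m}(S(x',\ba)-S(x'',\ba))|\le1$ for all $\ba$, so $|e_m(S;x')-e_m(S;x'')|\le C$. The sets $x'+E^{-n}[0,1)^u$, with $E^nx'=x$, tile $\T^u$, and their diameter tends to zero. Hence, for large $n$ and all $x$, the average in \eqref{eq:super2} is at least $e_m(S)-C$. Iterating \eqref{eq:super2} bounds the lower limit from below by $(e_m(S)-C)/m$. Now let $m\to\infty$.
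\end{proof}

The next lemma identifies $h(S)$ with the projection entropy of Feng and Hu \cite{FH}.

\begin{lemma}\label{lem:fold}
We have $h(S)=\log\ell-H(a_1\mid x,S)$. If $h(S)=0$, then $S$ is almost surely a function of $x$.
\end{lemma}

\begin{proof}
In this proof the points $x_j$ are taken modulo $\Z^u$. Put $F=H(a_1\mid x,S)=H(x_1\mid x_0,S)$ and $S^{(j)}=A^{-j}(S-S_j)$. The data $(x,[\ba]_j,S)$ and $(x_j,S^{(j)})$ determine each other. Stationarity and the chain rule give
\begin{equation}\label{eq:fold}
H([\ba]_n\mid x,S)=nF.
\end{equation}
On the other hand,
\[
n\log\ell=e_n(S)+H([\ba]_n\mid x,\cD_n(S))+O(1).
\]
The last entropy is at least $nF$ by \eqref{eq:fold}. We show that it is at most $nF+o(n)$.

Let $\varepsilon>0$. Approximating the conditional law of $x_1$ given $(x_0,S)$, we find a function $q(x_1,y)$ with
\[
\sum_{Ex_1=x_0}q(x_1,y)=1,\qquad\EE[-\log q(x_1,S)]<F+\varepsilon,
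\]
which is bounded away from zero and uniformly continuous in $y$, uniformly in $x_1$. From $(x,[\ba]_j,\cD_n(S))$ one can compute a point $y$ with $|y-S^{(j)}|\le C\|A\|^{n-j}$. When $n-j$ is large, Gibbs' inequality gives
\[
H\big(a_{j+1}\mid x,[\ba]_j,\cD_n(S)\big)\le\EE[-\log q(x_{j+1},y)]\le F+2\varepsilon .
\]
Summing over $j<n$ proves the formula.

If $h(S)=0$, then $F=\log\ell$, and \eqref{eq:fold} shows that $\ba$ is independent of $(x,S)$. Since $S$ is a function of $(x,\ba)$, it is a function of $x$.
\end{proof}

\section{Tail Functions and Proof of Theorem \ref{thm:1}}\label{sec:tail}

In this section $\phi$ is bounded and Borel, and $\T^u\times\R^d$ carries Lebesgue measure. The map $T$ pushes this measure forward to a multiple of itself.

\subsection{The Group of Periods}

A \emph{tail function} is a function $G\in L^\infty(\T^u\times\R^d)$ which, for every $n$, is almost everywhere of the form $G_n\circ T^n$. A \emph{period} of $G$ is a vector $v$ with $G(x,y+v)=G(x,y)$ almost everywhere. Let $U\subset\R^d$ be the set of common periods of all tail functions.

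\begin{lemma}\label{lem:subspace}
$U$ is an $A$-invariant linear subspace.
\end{lemma}

\begin{proof}
It is a closed subgroup. If $G$ is a tail function, so is $G\circ T$, and $v$ is a period of $G\circ T$ exactly when $Av$ is a period of $G$. Hence $AU\subset U$. The identity component $U^0$ is a subspace, it is open in $U$, and $AU^0=U^0$. If $v\in U$, then $A^nv\to0$, so $A^nv\in U^0$ for large $n$. Thus $v\in U^0$.
\end{proof}

We write $x\sim x'$ if $E^nx=E^nx'$ in $\T^u$ for some $n$. In that case we define $\kappa(x,x')\in\R^d$ by
\[
T^n(x,y)=T^n(x',y+\kappa(x,x')).
\]
This vector depends neither on $y$ nor on $n$. The next two lemmas adapt classical arguments of Schmidt \cite{Sc} and Lin \cite{Lin}.

\begin{lemma}\label{lem:gap}
Let $\mathcal C\subset\R^d\setminus U$ be compact and let $\varepsilon>0$. There are $\eta>0$ and a compact set $B\subset\T^u$ of measure greater than $1-\varepsilon$ such that $\kappa(x,x')\notin\mathcal C$ whenever $x,x'\in B$, $x\sim x'$ and $\operatorname{dist}(x,x')<\eta$.
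\end{lemma}

\begin{proof}
Convolution in $y$ preserves tail functions. So each $v\in\mathcal C$ fails to be a period of some tail function that is continuous in $y$. By compactness, finitely many such functions have no common period in $\mathcal C$. Let $G$ be the vector valued function that they form. For almost every $x$, every $x'\sim x$ and every $y$,
\begin{equation}\label{eq:tail}
G(x,y)=G(x',y+\kappa(x,x')).
\end{equation}

Let $P(x)$ be the closed group of periods of $G(x,\cdot)$. Translating a function does not change its periods, so $P(x)=P(x')$ in \eqref{eq:tail}. For a closed ball $J$, the measurable set $\{x:P(x)\cap J\ne\emptyset\}$ is then invariant under the dense subgroup $\bigcup_n\ker E^n$ of $\T^u$. Hence it is null or conull. Using countably many balls, we see that $P(x)$ is almost everywhere constant. Its elements are thus periods of $G$, and $P(x)\cap\mathcal C=\emptyset$ for almost every $x$.

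By Lusin's theorem there is a compact set $B$ of measure greater than $1-\varepsilon$, made of points with these properties, on which $x\mapsto G(x,\cdot)$ is continuous for locally uniform convergence. If no $\eta$ worked, we could pass to the limit in \eqref{eq:tail} and find $x\in B$ and $v\in\mathcal C\cap P(x)$.
\end{proof}

\begin{lemma}\label{lem:lin}
Let $\omega$ be an absolutely continuous probability measure on $\T^u\times\R^d$, and let $\omega'$ be its translate by $(0,v)$, with $v\in U$. Then $T^n_*\omega-T^n_*\omega'\to0$ in total variation.
\end{lemma}

\begin{proof}
The norm of the difference is nonincreasing in $n$. It equals $\int G_n\circ T^n\,d(\omega-\omega')$ for some $G_n$ with $|G_n|\le1$. A weak-$*$ limit point $G$ of the functions $G_n\circ T^n$ is a tail function. So the limit of the norms is $\int G\,d(\omega-\omega')=0$.
\end{proof}

\subsection{Entropy along the Periods}

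\begin{proposition}\label{prop:sat}
$h(S)\ge\chi(U)+h(\pi_US)$.
\end{proposition}

\begin{proof}
We may assume $U\ne0$. Let $Z$ be uniform on $[0,1)^d$ and let $\xi$ be uniform on the unit ball of $U$, independent of each other and of $(x,\ba)$. Fix $m$ and put
\[
X_n=S+A^nZ,\qquad X_n'=X_n+A^{n-m}\xi .
\]
Since $\mu_\phi$ is invariant, the laws of $(x,X_n)$ and $(x,X_n')$ are the images under $T^n$ of the laws of $(x,S+Z)$ and $(x,S+Z+A^{-m}\xi)$. The law of $(x,S+Z)$ is absolutely continuous, and $A^{-m}\xi\in U$. By Lemma \ref{lem:lin} and dominated convergence, the total variation distance between the laws of $(x,X_n)$ and $(x,X'_n)$ tends to zero.

For a random vector $X$ let
\[
J_n(X)=H\big(\cD_n(X)\mid x,\cD_{n-m}(X),\cD_n(\pi_UX)\big).
\]
Given the condition, $\cD_n(X)$ takes at most $Ce^{m\chi}$ values, whatever $n$ is. If two laws have a common part of mass $1-\varepsilon$, their values of $J_n$ therefore differ by an amount that tends to zero with $\varepsilon$, uniformly in $n$. Hence $J_n(X_n)-J_n(X_n')\to0$. Moreover $|J_n(X_n)-J_n(S)|\le C$, because corresponding cells of $X_n$ and $S$ nearly determine each other.

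The vector $X_n$ determines $\pi_UX_n'$ and nearly determines $\cD_{n-m}(X_n')$. Given $(x,X_n)$, the vector $A^{-n}X_n'$ is a translate of $A^{-m}\xi$, which lies in any given unit cube with probability at most $Ce^{-m\chi(U)}$. Thus
\[
J_n(X_n')\ge H\big(\cD_n(X'_n)\mid x,X_n\big)-C\ge m\chi(U)-C .
\]
Consequently $J_n(S)\ge m\chi(U)-C$ for all large $n$. For these $n$, the chain rule and \eqref{eq:super} give
\begin{align*}
e_n(S)&\ge e_{n-m}(S)+H\big(\cD_n(\pi_US)\mid x,\cD_{n-m}(S)\big)+J_n(S)-C\\
&\ge e_{n-m}(S)+e_m(\pi_US)+m\chi(U)-C .
\end{align*}
It follows that $m\,h(S)\ge e_m(\pi_US)+m\chi(U)-C$. Divide by $m$ and let $m\to\infty$.
\end{proof}

\subsection{Systems without Periods}

\begin{proposition}\label{prop:noper}
If $U=0$, then $h(S)\ge h_*(S)$.
\end{proposition}

\begin{proof}
Fix $m$. Put $\delta=\|A^{-m}\|^{-1}$ and $R=\sqrt d+2\sup|S|$, and choose $q$ with $\sup|S-S_q|\le\delta$. Apply Lemma \ref{lem:gap} to $\mathcal C=\{\delta\le|v|\le R\}$ and $\varepsilon=1/(m(q+1))$. Shrinking $B$ slightly, we may also assume that $\phi|_B$ is continuous. The event
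\[
\Omega_j=\{x_j,\dots,x_{j+q}\in B\}
\]
has probability at least $1-1/m$.

Let $M$ be large and $j\ge n+M$. Consider two points $(x,\ba)$ and $(x,\ba')$ of $\Omega_j$ with $\sigma^n\ba=\sigma^n\ba'$ and with the same cell $\cD_j(S)$. By \eqref{eq:close} and the uniform continuity of $\phi|_B$, we can choose $M$, independently of $n$ and $j$, so that
\[
|x_j-x_j'|<\eta\qquad\text{and}\qquad|S(x_j,\sigma^j\ba)-S(x_j',\sigma^j\ba)|\le3\delta.
\]
By \eqref{eq:rec},
\[
\kappa(x_j,x_j')=A^{-j}\big(S_j(x,\ba)-S_j(x,\ba')\big),
\]
and this vector has norm at most $R$. By Lemma \ref{lem:gap} its norm is less than $\delta$. Hence $|A^{-j}(S(x,\ba)-S(x,\ba'))|\le4\delta$, and so $|A^{-j-m}(S(x,\ba)-S(x,\ba'))|\le4$.

Given $(x,\sigma^n\ba,\cD_j(S))$, the cell $\cD_{j+m}(S)$ thus takes at most $C$ values on $\Omega_j$. It takes at most $Ce^{m\chi}$ values on the complement, whose probability is at most $1/m$. Therefore
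\[
H\big(\cD_{j+m}(S)\mid x,\sigma^n\ba,\cD_j(S)\big)\le C\qquad(j\ge n+M),
\]
with $C$ independent of $m$. Summing over $j=n+M,\,n+M+m,\dots$ up to $Kn$, we get
\[
H\big(\cD_{Kn}(S)\mid x,\sigma^n\ba\big)\le e_{n+M}(S)+C\,\frac{Kn}m+C .
\]
Divide by $n$, and let first $n$ and then $m$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
The subspace $0$ satisfies the first inequality. Let $W$ be an invariant subspace of maximal dimension that satisfies it, and let $U\subset\R^d/W$ be the group of periods of the quotient system. By Proposition \ref{prop:sat}, $\pi_W^{-1}(U)$ satisfies the first inequality too. So $U=0$, and Proposition \ref{prop:noper} gives the second one.
\end{proof}

\section{Separation along the Unstable Leaves}\label{sec:separation}

In this section we prove Proposition \ref{prop:sep}. We begin with a known fact, which is used again in section \ref{sec:ac}.

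\begin{lemma}\label{lem:const}
Let $f$ be a mixing transformation of a probability space, let $L\in GL_k(\R)$, and let $V(z)$ be a measurable family of subspaces of $\R^k$. Assume that $V(fz)\subset LV(z)$ almost everywhere, or that $V(fz)\supset LV(z)$ almost everywhere. Then $V(z)$ is almost everywhere equal to a fixed $L$-invariant subspace.
\end{lemma}

\begin{proof}
The functions $\dim V\circ f$ and $\dim V$ have the same integral. So $V(fz)=LV(z)$, and the dimension is constant by ergodicity. Passing to an exterior power, we may assume that $V(z)$ is a line. By Poincar\'e recurrence, this line is almost surely recurrent under $L$.

The Jordan form shows that a recurrent line lies in one of finitely many invariant subspaces, on each of which $L$ is a similarity for some inner product. By ergodicity it is almost always the same subspace. The angle between $V(z)$ and $V(z')$ is then invariant under the ergodic map $f\times f$, hence constant. It is arbitrarily small with positive probability, so it vanishes.
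\end{proof}

It suffices to prove Proposition \ref{prop:sep} for $W=0$, because $\pi_W\phi$ is Lipschitz with coefficients $\pi_Wc_k$. Write $\Gamma=\Gamma_0$, and assume $\Gamma\neq0$, as otherwise there is nothing to prove. Recall that $\phi$, and hence $S(\cdot,\ba)$, is invariant under translation by $\Gamma^\perp$. For $t\in\Gamma\setminus\{0\}$ put
\[
Q(x,t,\ba)=\frac{S(x+t,\ba)-S(x,\ba)}{|t|}.
\]
This quotient is bounded, and its law under $\nu$ depends only on $t$ and on $x$ modulo $\Z^u$. The following is a measurable form of a non-integrability condition in the sense of Dolgopyat \cite{Do}.

\begin{lemma}\label{lem:spread}
There are $\varepsilon>0$ and a set $B\subset\T^u$ of positive measure such that
\[
\nu\{\ba:|Q(x,t,\ba)-b|\le3\varepsilon\}\le1-\varepsilon
\]
for all $x\in B$, all $b\in\R^d$ and all $t\in\Gamma$ with $0<|t|\le\varepsilon$.
\end{lemma}

\begin{proof}
Let $N(x)$ be the space of $e\in\R^u$ for which $DS(x,\cdot)e$ is $\nu$-almost surely constant. By \eqref{eq:der} we have $N(Ex)\subset EN(x)$. Lemma \ref{lem:const} shows that $N(x)$ is almost everywhere a fixed invariant subspace $N$. Since $DS(x,\cdot)$ has mean zero, $DS$ vanishes on $N$ almost surely. By \eqref{eq:der} so does $D\phi$. Hence every $k$ with $c_k\ne0$ lies in $N^\perp$, and $\Gamma\subset N^\perp$.

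For almost every $x$, the variance of $DS(x,\cdot)e$ is thus positive for all unit vectors $e\in\Gamma$, and it is bounded below by compactness. So there is $\gamma(x)>0$ such that $Q(x,t,\cdot)$ has variance at least $\gamma(x)$ when $t\in\Gamma$ and $0<|t|\le\gamma(x)$. Choose $B$ on which $\gamma$ is bounded below. If the stated inequality fails, the variance of $Q(x,t,\cdot)$ is at most $C\varepsilon$, which is impossible for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sep}]
Define $Q_q$ like $Q$, with $S_q$ in place of $S$. As $\phi$ is Lipschitz, we can fix $q$ with $|Q-Q_q|\le\varepsilon$ everywhere. Choose $K$ so large that
\[
(1-\varepsilon)^\beta\le\ell^{-2},\qquad\text{where}\quad\beta=\frac{(K-2)\Leb(B)}{2q}.
\]
Call $j$ a \emph{good time} if it is a multiple of $q$ in $[2n,Kn]$ and $x_j\in B$. Let $\Omega_n$ be the event that there are at least $\beta n$ good times. The ergodic theorem gives $\PP(\Omega_n)\to1$.

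Fix $w\in\A^n$ and put $\ba'=w\,\sigma^n\ba$. Say that $w$ is \emph{distant} if $x_n'-x_n\notin\Gamma^\perp$. This event depends only on $[\ba]_n$. On it, let $t_j$ be the orthogonal projection of $x_j'-x_j$ to $\Gamma$. Since $\Gamma^\perp$ is rational and $E$-invariant, \eqref{eq:close} gives, for large $n$,
\[
c\|E\|^{-j}\le|t_j|\le\varepsilon\qquad(2n\le j\le Kn).
\]
By \eqref{eq:rec},
\[
S(x,\ba')-S(x,\ba)=|t_j|\,A^j\big(Q(x_j,t_j,\sigma^j\ba)-b_j\big),
\]
where $b_j$ is a function of $(x,[\ba]_j)$. The cells of $\cD_{K'n}$ have diameter at most $C\|A\|^{K'n}$. We can therefore fix $K'$ such that, for large $n$, the following holds. If $w$ is distant and $S(x,\ba')\in\cD_{K'n}(S(x,\ba))$, then
\begin{equation}\label{eq:trial}
|Q_q(x_j,t_j,\sigma^j\ba)-b_j|\le2\varepsilon
\end{equation}
for every $j\in[2n,Kn]$.

Whether $j$ is a good time is decided by $(x,[\ba]_j)$. Whether \eqref{eq:trial} holds is decided by $(x,[\ba]_{j+q})$. At a good time, Lemma \ref{lem:spread} bounds the probability of \eqref{eq:trial}, conditioned on $(x,[\ba]_j)$, by $1-\varepsilon$. Conditioning at the successive good times, we obtain
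\[
\PP\big(\Omega_n,\ w\text{ is distant},\ S(x,\ba')\in\cD_{K'n}(S(x,\ba))\big)\le(1-\varepsilon)^{\beta n}\le\ell^{-2n}.
\]

Now sum over the $\ell^n$ words $w$. With probability tending to one, no distant word gives a point in the cell $\cD_{K'n}(S)$. On that event, $(x,\sigma^n\ba,\cD_{K'n}(S))$ determines the image of $x_n$ in $\T_0$. Given $(x,\sigma^n\ba)$, this image is uniform on $\ell_0^n$ points. Hence
\[
H\big(\cD_{K'n}(S)\mid x,\sigma^n\ba\big)\ge n\log\ell_0-o(n).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:dimension}

Put $n_i=\lfloor n/\chi_i\rfloor$ and $n_{p+1}=0$. Summation by parts gives
\begin{equation}\label{eq:parts}
\sum_{i=1}^ph_i(n_i-n_{i+1})=ns_\phi+O(1).
\end{equation}
We bound the upper box dimensions from above, and the lower local dimensions from below. This proves all the assertions. Indeed, the upper local dimension of a measure is almost everywhere at most the upper box dimension of its support, and a lower bound for the local dimension is one for the Hausdorff dimension of the support.

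\subsection{The Upper Bound}

\begin{lemma}
There are invariant subspaces $W_1\supset\dots\supset W_p$ with $f_i(W_i)=h_i$.
\end{lemma}

\begin{proof}
We have $\Gamma_{W\cap W'}=\Gamma_W+\Gamma_{W'}$ and $\Gamma_{W+W'}\subset\Gamma_W\cap\Gamma_{W'}$. Since $E$ is expanding, it follows that
\[
f_i(W\cap W')+f_i(W+W')\le f_i(W)+f_i(W').
\]
Suppose that $W'$ minimizes $f_{i-1}$ and that $W$ minimizes $f_i$. The function $f_i-f_{i-1}$ increases with the subspace, so $f_i(W+W')\ge f_i(W')$. Hence $W\cap W'$ minimizes $f_i$, and we conclude by induction.
\end{proof}

Fix $x$. For each $i$ and each $j\in(n_{i+1},n_i]$, record the image of $x_j$ in $\T_{W_i}$. As $\T_{W_i}$ is a factor of $\T_{W_{i+1}}$, there are at most $\prod_i\ell_{W_i}^{\,n_i-n_{i+1}}$ records. A record determines $\pi_{W_i}\phi(x_j)$ for these $i$ and $j$. So the values of $S$ with a given record lie in a translate of
\[
A^{n_1}\mathbb B+\sum_iA^{n_{i+1}}(W_i\cap\mathbb B),
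\]
where $\mathbb B$ is a ball of radius $C$.

On $Y_j$ we have $\|A^k\|=e^{-k\chi_j+o(k)}$. Take a basis of $Y_j$ adapted to the flag $(W_i\cap Y_j)_i$, and consider one of its vectors. Let $i$ be the last index for which it lies in $W_i$, with $i=0$ if there is none. The corresponding coordinate of the set above ranges in an interval of length $e^{-\chi_jn_{i+1}+o(n)}$. To cover it we need $e^{\chi_j(n_j-n_{i+1})+o(n)}$ intervals of length $e^{-n}$ if $i\ge j$, and $e^{o(n)}$ otherwise.

Multiplying these numbers and using \eqref{eq:parts}, we cover $\Lambda_x^\phi$ by
\[
\exp\Big(\sum_if_i(W_i)(n_i-n_{i+1})+o(n)\Big)=e^{ns_\phi+o(n)}
\]
cubes of side $e^{-n}$, uniformly in $x$. Since $\Lambda^\phi_x$ is a Lipschitz function of $x$ in the Hausdorff metric, $\Lambda^\phi$ is covered by $e^{n(u+s_\phi)+o(n)}$ such cubes.

\subsection{The Lower Bound}

Let $S^{[i]}$ be the image of $S$ in $\R^d/(Y_{i+1}\oplus\dots\oplus Y_p)$. Theorem \ref{thm:1} and Proposition \ref{prop:sep}, applied to this quotient, give
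\begin{equation}\label{eq:hi}
h(S^{[i]})\ge h_i .
\end{equation}
We convert this into a pointwise estimate by means of R\'enyi entropies, following an idea of \cite{PS,SS}.

For $0<t\le1$ and a discrete variable $X$, let $H_t(X)=-\frac1t\log\sum_\xi\PP(X=\xi)^{1+t}$. If each value of $X$ is compatible with at most $C$ values of $X'$, H\"older's inequality gives
\[
H_t(X)\ge H_t(X,X')-\log C\ge H_t(X')-\log C.
\]
For $L\in GL_d(\R)$ put $R_t(L)=\inf_xH_t(\cD_L(S(x,\cdot)))$.

\begin{lemma}\label{lem:renyi}
If $\|L\|\le1$, then $R_t(A^nL)\ge R_t(A^n)+R_t(L)-C$, with $C$ independent of $t$, $n$ and $L$. For every $\varepsilon>0$ and every small enough $t$, we have $R_t(A^n)\ge(h(S)-\varepsilon)n$ for all large $n$.
\end{lemma}

\begin{proof}
Fix $x$, and let $X=\cD_n(S_n)$ and $X'=\cD_{A^nL}(S)$. The variable $X$ is a function of $[\ba]_n$, so convexity gives
\[
\sum_{\xi,\xi'}\PP(X=\xi,X'=\xi')^{1+t}\le\sum_\xi\PP(X=\xi)^{1+t}\cdot\max_w\sum_{\xi'}\PP\big(X'=\xi'\mid[\ba]_n=w\big)^{1+t}.
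\]
Given $[\ba]_n$, the variable $X'$ is the cell of $S(x_n,\sigma^n\ba)$ in a translate of $\cD_L$. Hence $H_t(X,X')\ge H_t(X)+R_t(L)-C$. Finally, $X'$ nearly determines $X$, and $X$ nearly determines $\cD_n(S)$. This proves the first assertion.

By Lemma \ref{lem:super} we can fix $m>4C/\varepsilon$ with $\inf_xe_m(S;x)>(h(S)-\varepsilon/4)m$. Only finitely many cells of $\cD_m$ are involved, so $H_t$ converges to Shannon entropy as $t\to0$, uniformly in $x$. Thus $R_t(A^m)-C\ge(h(S)-\varepsilon/2)m$ for small $t$. Iterating the first assertion gives the second.
\end{proof}

Let $R^{[i]}_t$ be the function $R_t$ of the system $S^{[i]}$, with $R_t^{[0]}=0$. Fix $\varepsilon>0$ and a small $t$, and put $r=e^{-(1+\varepsilon)n}$. For large $n$ the map $rA^{-n_i}$ has norm at most one on the $i$-th quotient. A cell of the partition it defines there nearly determines the corresponding cell in the next smaller quotient. Lemma \ref{lem:renyi} and \eqref{eq:hi} therefore give
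\[
R_t^{[i]}(rA^{-n_{i+1}})\ge(h_i-\varepsilon)(n_i-n_{i+1})+R_t^{[i-1]}(rA^{-n_i})-C .
\]
Adding these inequalities and using \eqref{eq:parts}, we find, for large $n$ and every $x$,
\[
\sum_{J\in\cD_{r\,\mathrm{Id}}}\mu_{\phi,x}(J)^{1+t}\le r^{t(s_\phi-C\varepsilon)}.
\]
Hence $\int\mu_{\phi,x}(B(y,r))^t\,d\mu_{\phi,x}(y)\le Cr^{t(s_\phi-C\varepsilon)}$. By Markov's inequality and the Borel--Cantelli lemma, the lower local dimension of $\mu_{\phi,x}$ is almost everywhere at least $s_\phi-C\varepsilon$.

For $\mu_\phi$, divide $\T^u$ into cubes $I$ of side comparable to $r$. Jensen's inequality gives
\[
\mu_\phi(I\times J)^{1+t}\le\Leb(I)^t\int_I\mu_{\phi,x}(J)^{1+t}\,dx,
\]
and the same argument yields the bound $u+s_\phi-C\varepsilon$. Letting $\varepsilon\to0$ completes the proof of Theorem \ref{thm:2}. \qed

\section{Proof of Theorem \ref{thm:3}}\label{sec:ac}

The set $\pi_W\Lambda^\phi_x$ is covered by $\ell_W^n$ sets of volume $Ce^{-n(\chi-\chi(W))}$. This proves the second assertion. From now on we assume that
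\begin{equation}\label{eq:fat}
\log\ell_W+\chi(W)>\chi\qquad\text{for every invariant }W\ne\R^d .
\end{equation}

\subsection{The Slopes through a Point}

Let $\PP_z$ be the conditional law on $\Sigma$ given $(x,S)=z$. Let $V(z)\subset\R^d$ be the smallest subspace modulo which the matrix $DS$ is $\PP_z$-almost surely constant.

\begin{proposition}\label{prop:span}
$V(z)=\R^d$ for $\mu_\phi$-almost every $z$.
\end{proposition}

\begin{proof}
Put $z'=(x_1,S(x_1,\sigma\ba))$, so that $(x,S)=Tz'$. Modulo $V(Tz')$, the matrix $DS(x,\ba)$ is a function of $z'$. By \eqref{eq:der}, so is $A\,DS(x_1,\sigma\ba)$. Hence $AV(z')\subset V(Tz')$. By Lemma \ref{lem:const}, $V(z)$ is almost everywhere a fixed invariant subspace $V$. Suppose that $V\ne\R^d$.

\emph{Step 1: a linear relation between slope and position.} On $\operatorname{Hom}(\R^u,\R^d/V)$ consider the invertible operator $A'\theta=A\theta E^{-1}$, whose spectral radius is less than one. By \eqref{eq:der}, $\widetilde S=(S,\pi_VDS)$ is the series of the system with linear part $A\oplus A'$ and bounded Borel function $(\phi,\pi_VD\phi\,E^{-1})$. The pairs $(x,\widetilde S)$ and $(x,S)$ determine each other. So Lemma \ref{lem:fold} gives
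\[
h(\widetilde S)=h(S)\le\chi .
\]
Let $\widetilde W$ be the subspace given by Theorem \ref{thm:1} for $\widetilde S$, and let $W$ be its projection to $\R^d$. Then $\pi_WS$ is a quotient of $\pi_{\widetilde W}\widetilde S$, and Proposition \ref{prop:sep} yields
\[
\chi\ge\chi(\widetilde W)+h(\pi_{\widetilde W}\widetilde S)\ge\chi(W)+\log\ell_W .
\]
By \eqref{eq:fat} we have $W=\R^d$. It follows that $\chi(\widetilde W)=\chi$ and $h(\pi_{\widetilde W}\widetilde S)=0$.

The first equality means that $\widetilde W$ projects injectively to $\R^d$. It is thus the graph of a linear map $L:\R^d\to\operatorname{Hom}(\R^u,\R^d/V)$ with $LA=A'L$. By the second equality and Lemma \ref{lem:fold}, the series
\[
\pi_VDS-LS=\sum_{j\ge1}(A')^{j-1}\psi(x_j),\qquad\psi=\pi_VD\phi\,E^{-1}-L\phi,
\]
is a function of $x$. All the frequencies of $\psi$ lie in $\cK$, so the terms of this series are martingale differences, orthogonal to the functions of $x$. Hence $\psi=0$. Writing $v\otimes\xi$ for the map $e\mapsto(\xi\cdot e)v$, we obtain
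\begin{equation}\label{eq:rankone}
Lc_k=2\pi i\,(\pi_Vc_k)\otimes(E^T)^{-1}k\qquad(k\in\cK).
\end{equation}

\emph{Step 2: this relation contradicts \eqref{eq:fat}.} The subspace $W'=\ker L$ is invariant, and $\Gamma_{W'}=\Gamma_V$ by \eqref{eq:rankone}. We have $\ell_V>1$ by \eqref{eq:fat}, so $\Gamma_V\neq0$ and $W'\ne\R^d$.

The range $R$ of $L$ is $A'$-invariant, and $(A')^{-1}(v\otimes\xi)=A^{-1}v\otimes E^T\xi$. By \eqref{eq:rankone}, the complexification of $R$ contains elements $v_1\otimes\xi_1,\dots,v_q\otimes\xi_q$, where the $v_i$ are nonzero and the $\xi_i$ form a basis of $\Gamma_V$.

The Gram matrix of their images under $(A')^{-n}$ is the entrywise product $G\circ G'$ of the Gram matrices of $(A^{-n}v_i)$ and $((E^T)^n\xi_i)$. Oppenheim's inequality for positive semidefinite matrices \cite[Section 7.8]{HJ} states that $\det(G\circ G')\ge\det G'\prod_iG_{ii}$. As $|A^{-n}v_i|\ge|v_i|$, the exterior product of these images has norm at least $c\,\ell_V^n$.

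On the other hand, $(A')^{-1}$ expands every vector in a suitable Euclidean norm. So the norm of this exterior product is at most $C\,|\det A'|_R|^{-n}=Ce^{n(\chi-\chi(W'))}$. Therefore $\log\ell_{W'}=\log\ell_V\le\chi-\chi(W')$, which contradicts \eqref{eq:fat}.
\end{proof}

\subsection{Conclusion of the Proof}

We use the following theorem of De Philippis and Rindler \cite[Corollary 1.12]{DR}. \emph{Let $\tau_1,\dots,\tau_k$ be finite $\R^k$-valued measures on $\R^k$ whose divergences are finite measures. Let $\omega$ be a positive Radon measure with $\omega\ll|\tau_i|$ for all $i$, such that the vectors $d\tau_i/d|\tau_i|$ span $\R^k$ at $\omega$-almost every point. Then $\omega$ is absolutely continuous.} By means of cutoff functions, the theorem applies on $\T^u\times\R^d$, with $k=u+d$.

Let $n\ge0$, let $g$ be a real trigonometric monomial on $\T^u$, and let $e$ be a vector of the standard basis of $\R^u$. Let $\tau_{n,g,e}$ be the image under $(x,S)$ of the vector measure $g(x_n)\,(e,DS\,e)\,\PP$. The flow $(x_j)\mapsto(x_j+tE^{-j}e)$ preserves Haar measure on $\Sigma$. Differentiating along it, we get for every smooth function $f$
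\[
\int\nabla f\cdot d\tau_{n,g,e}=-\EE\big[f(x,S)\,Dg(x_n)E^{-n}e\big].
\]
So the divergence of $\tau_{n,g,e}$ is a finite measure. The density of $\tau_{n,g,e}$ with respect to $\mu_\phi$ is
\[
z\longmapsto\int g(x_n)\,(e,DS\,e)\,d\PP_z .
\]

Suppose that a covector $(\alpha,\beta)$ annihilates all these densities at a typical point $z$. The functions $g(x_n)$ span a dense subspace of $C(\Sigma)$, so $\alpha+\beta\,DS=0$ holds $\PP_z$-almost surely. Then $\beta$ vanishes on $V(z)$. Proposition \ref{prop:span} gives $\beta=0$, and hence $\alpha=0$.

Up to a null set, $\T^u\times\R^d$ is therefore a countable union of Borel sets, on each of which $u+d$ fixed densities are linearly independent. By the quoted theorem, the restriction of $\mu_\phi$ to each of these sets is absolutely continuous. This proves Theorem \ref{thm:3}. \qed

\end{document}
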